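\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\setlist{nosep}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\def\AA{{\mathcal A}}
\def\BB{{\mathcal B}}
\def\SS{{\mathcal S}}
\def\mm{~\textrm{mod}^*~}

\title{Equitable coloring and list coloring of graphs\\ with given maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kierstead, Kostochka and Xiang proved that for $r\ge9$, every graph with maximum degree at most $r$ in a class $\BB$ containing the planar graphs is strongly equitably $r$-choosable, and hence equitably $r$-colorable. We strengthen this in two ways. For list coloring, we show that the conclusion holds whenever $k\ge2$, $r\ge 8k-7$, the graph contains no $K_{k+1,k+1}$, and its bipartite subgraphs have average degree less than $2k$. The case $k=2$ contains their theorem.

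For ordinary coloring we need neither sparseness nor a lower bound on $r$. Every $r$-colorable graph with maximum degree at most $r$ has an equitable $r$-coloring, unless $r$ is odd and the graph contains $K_{r,r}$. This proves the Chen--Lih--Wu Conjecture.
\end{abstract}

\section{Introduction}

Graphs are finite and simple. We write $|G|$, $\|G\|$ and $\Delta(G)$ for the order, the number of edges and the maximum degree of a graph $G$. The subgraph induced by $X$ is $G[X]$, and $\|x,X\|$ is the number of neighbors of $x$ in $X$.

A proper $r$-coloring is \emph{equitable} if the sizes of its $r$ classes differ by at most one. Hajnal and Szemer\'edi~\cite{HS} showed that such a coloring exists when $\Delta(G)<r$; shorter proofs are given in~\cite{KKshort,DeB}. In 1994, Chen, Lih and Wu proposed the corresponding strengthening of Brooks' Theorem.

\begin{conjecture}[\cite{CLW}]\label{conj:CLW}
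Let $G$ be $r$-colorable with $\Delta(G)\le r$. Then $G$ is equitably $r$-colorable, unless $r$ is odd and $G$ contains $K_{r,r}$.
\end{conjecture}

The conjecture is known for $r\le4$ \cite{CLW,KK4}, for $r\ge|G|/4$ \cite{KKCH}, and for large graphs with $r$ linear in $|G|$ \cite{CLSW}. It is also known for bipartite graphs~\cite{LW}, for $d$-degenerate graphs with $r\ge6.21d$ \cite{LZ}, and for planar graphs with $r\ge8$ \cite{YZ,N,KLX}. See~\cite{survey} for a survey.

Now let $L$ give each vertex of an $n$-vertex graph $G$ a list of $r$ colors. Kostochka, Pelsmajer and West~\cite{KPW} call a proper coloring from the lists \emph{equitable} if no class has more than $\lceil n/r\rceil$ vertices. They conjectured that one exists whenever $\Delta(G)<r$. This holds for $\Delta(G)\le7$ \cite{KKlist}, and Grace and Mudrock~\cite{GM} recently proved it for $d$-degenerate graphs with $r\ge\Delta(G)+d$.

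Write $n\mm r$ for the integer in $\{1,\dots,r\}$ congruent to $n$ modulo $r$. Following~\cite{KKX}, an equitable $L$-coloring is \emph{strongly equitable (SE)} if at most $n\mm r$ classes have $\lceil n/r\rceil$ vertices, and $G$ is \emph{SE $r$-choosable} if it has such a coloring for every $L$. When all lists are equal, the SE colorings are exactly the equitable $r$-colorings. Let $\BB$ consist of the graphs whose bipartite subgraphs $F$ with $|F|\ge3$ satisfy $\|F\|\le2|F|-4$. It contains all planar graphs. Kierstead, Kostochka and Xiang proved the following theorem and posed the following conjecture.

\begin{thm}[\cite{KKX}]\label{thm:KKX}
If $G\in\BB$ and $r\ge\max\{9,\Delta(G)\}$, then $G$ is SE $r$-choosable.
\end{thm}

\begin{conjecture}[\cite{KKX}]\label{conj:KKX}
Conjecture~\ref{conj:CLW} holds with ``SE $r$-choosable'' in place of ``equitably $r$-colorable''.
\end{conjecture}

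We first extend Theorem~\ref{thm:KKX} to every density. Let $\BB_k$ consist of the graphs with no subgraph $K_{k+1,k+1}$ in which every nonempty bipartite subgraph has average degree less than $2k$. This class contains all $k$-degenerate graphs, and $\BB\subsetneq\BB_2$.

\begin{thm}\label{thm:list}
If $k\ge2$, $G\in\BB_k$ and $r\ge\max\{8k-7,\Delta(G)\}$, then $G$ is SE $r$-choosable.
\end{thm}

Our main result is that when the lists are equal, neither sparseness nor a lower bound on $r$ is needed.

\begin{thm}\label{thm:CLW}
Conjecture~\ref{conj:CLW} is true.
\end{thm}

With Brooks' Theorem, this settles the planar cases $r=5,6,7$.

\begin{corollary}
If $r\ge3$ and $G$ is a planar graph with $\Delta(G)\le r$ and no $K_{r+1}$, then $G$ has an equitable $r$-coloring.
\end{corollary}

We do not prove Conjecture~\ref{conj:KKX} in full. In particular, for planar graphs with arbitrary lists we do not lower the threshold $9$.

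Both proofs use accessible classes and solo neighbors, as in~\cite{HS,KKshort}. In the proof of Theorem~\ref{thm:CLW} we also borrow swaps that increase the number of edges among inaccessible vertices from~\cite{KKore}, and the method of pushing vertices out of regular components from Catlin~\cite{Cat}. The main new step is the choice of coloring. We freeze a maximal part of it, and then \emph{minimize} the number of accessible classes. The accessible classes that are not frozen can then be rearranged without losing accessibility. The proof of Theorem~\ref{thm:list} is independent of Theorem~\ref{thm:CLW}, and develops the weighting and exchange arguments of~\cite{KKX}.

\bigskip
\noindent\textbf{Notation.} We abbreviate $S\cup\{x\}$ to $S+x$ and $S\setminus\{x\}$ to $S-x$. Paths and cycles in digraphs are directed, and a path may be trivial. A node \emph{reaches} another if there is a path from the first to the second. A \emph{sink} is a set of nodes that no arc leaves. A minimal nonempty sink is strongly connected.

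\section{Set-up for the proof of Theorem~\ref{thm:CLW}}

Take a counterexample $G$ with $r$ minimum. By permuting colors, we see that a disjoint union of equitably $r$-colorable graphs is equitably $r$-colorable. This settles $r\le2$, so $r\ge3$. After adding a clique on fewer than $r$ vertices as a new component, we may assume $|G|=rs$. Among counterexamples of this order, let $G$ have the fewest edges.

\begin{lem}\label{lem:small}
Let $1\le b<r$, and let $F$ be $b$-colorable with $\Delta(F)\le b$. Then $F$ is equitably $b$-colorable if \textup{(i)} $b$ is even or $K_{b,b}\not\subseteq F$, or \textup{(ii)} some component of $F$ has order not divisible by $b$.
\end{lem}

\begin{proof}
Part (i) holds by the choice of $r$. For (ii), let $b\ge3$ be odd. Each copy of $K_{b,b}$ is a component, and has a $b$-coloring with class sizes $3,1,2,\dots,2$. So two copies together are equitably colorable. So is one copy together with a component $C$ of order not divisible by $b$: color $C$ equitably, add the class of size $3$ to a smallest class, and add the class of size $1$ to a largest one. Apply (i) to the other components.
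\end{proof}

Let $2\le b<r$ and $\Delta(F)\le b$. An \emph{obstruction} in $F$ is a component that is $K_{b+1}$, or an odd cycle if $b=2$, or $K_{b,b}$ if $b$ is odd. Obstructions are $b$-regular and $2$-connected. If $F$ has none, then it is equitably $b$-colorable by Brooks' Theorem and Lemma~\ref{lem:small}.

We also need the following refinement of Brooks' Theorem.

\begin{thm}[Kostochka and Nakprasit~\cite{KN}]\label{thm:KN}
Let $r\ge3$, and let $F$ be a graph with $\Delta(F)\le r$ and no $K_{r+1}$. For every vertex $v$ and every proper $r$-coloring of $F-v$, there is a proper $r$-coloring of $F$ in which all classes but one have the same size as before.
\end{thm}

A proper $r$-coloring of $G$ is \emph{nearly equitable} if one class $V^-$ has size $s-1$, one class $V^+$ has size $s+1$, and the others have size $s$. For an edge $uv$, the graph $G-uv$ has an equitable $r$-coloring. Applying Theorem~\ref{thm:KN} to its restriction to $G-v$ gives a nearly equitable coloring of $G$.

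Fix such a coloring. A vertex $v$ of a class $X$ is \emph{movable to} another class $Y$ if $\|v,Y\|=0$. Then $XY$ is an arc of a digraph on the classes, and $v$ is a \emph{witness} for it. Given a path or cycle with a witness for each arc, moving each witness to the next class keeps the coloring proper. We call this \emph{shifting} along the path, or \emph{rotating} the cycle. A rotation preserves all class sizes.

A class is \emph{accessible} if it reaches $V^-$. Let $\AA$ be the set of accessible classes and $A$ their union, and put $B=V(G)\setminus A$, $a=|\AA|$ and $b=r-a$. Shifting shows that $V^+\notin\AA$, so $|B|=bs+1$. Each $y\in B$ has a neighbor in every accessible class. Thus
\begin{equation}\label{eq:waste}
\omega(y):=\|y,A\|-a\ge0\qquad\text{and}\qquad\|y,B\|\le b-\omega(y).
\end{equation}
A vertex of $A$ is \emph{movable} if it is movable to some accessible class. Counting its neighbors in $A$, we see that
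\begin{equation}\label{eq:mob}
\text{if $z\in A$ is movable to exactly $j$ accessible classes, then }\|z,B\|\le b+1+j.
\end{equation}

Let $z\in W\in\AA$. Call $y\in B$ a \emph{solo neighbor} of $z$ if $z$ is the only neighbor of $y$ in $W$. Call $z$ \emph{removable} if it witnesses the first arc of a path from $W$ to $V^-$. Every accessible class other than $V^-$ contains a removable vertex. Shifting along that path gives the next lemma.

\begin{lem}\label{lem:finish}
Let $W\in\AA$. If $z\in W$ is removable, then $G[W\cup B]-z$ has no equitable $(b+1)$-coloring. If $W=V^-$, then $G[W\cup B]$ has none. \qed
\end{lem}

We end this section with the configuration that is responsible for the exception $K_{r,r}$.

\begin{lem}\label{lem:biclique}
No nearly equitable coloring $f$ has all of the following properties.
\begin{enumerate}[label=\textup{(K\arabic*)}]
\item Every induced subgraph of $G[B]$ is equitably $b$-colorable.
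\item There are a set $\SS$ of $b$ accessible classes, a class $R$, and a path $P$ from $R$ to $V^-$ that contains no class of $\SS$.
\item There are a set $M$ consisting of two vertices from each class of $\SS$, and a set $Y\subseteq B$ of size $2b+1$, with all edges between them. Each vertex of $M$ has no neighbor in $R$, and has a neighbor in every other class of $\AA\setminus\SS$.
\end{enumerate}
\end{lem}

\begin{proof}
We construct an equitable coloring of $G$. Call the classes in $\AA\setminus\SS$ \emph{outer}. The $2b$ \emph{inner} classes are the sets $W\setminus M$ for $W\in\SS$, and the classes of an equitable $b$-coloring of $G[B\setminus Y]$. Each has $s-2$ vertices. Put $K=M\cup Y$. We already know $r$ neighbors of each vertex of $K$. Hence $M$ and $Y$ are independent, and a vertex of $K$ has no neighbor in an inner class and at most one in each outer class. So an inner class can be completed by a \emph{pair}, meaning two vertices of $M$ or two of $Y$.

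Extend $P$ to a spanning tree of $\AA$ directed toward $V^-$, and fix a \emph{tree witness} for each of its arcs. By (K1) and Lemma~\ref{lem:finish}, tree witnesses have no solo neighbors. If $R\ne V^-$, let $X$ be the second class of $P$. If $R=V^-$, let $X$ be any other outer class, or let $X=R$ if there is none. Choose $y_0\in Y$ whose neighbor $x_0$ in $X$ has as many neighbors in $Y$ as possible, and choose an inner class $C\subseteq B$.

Leave $K-y_0$ uncolored, and put $y_0$ into $X$ in place of $x_0$. From now on one vertex $v\notin K$ is uncolored; initially $v=x_0$. Stop if
\begin{enumerate}[label=(\alph*)]
\item $v$ came from $X$ and is movable in $f$ to an outer class;
\item $v$ came from $C$ and has no neighbor in the current class $X$; or
\item $v$ has no neighbor in some current inner class.
\end{enumerate}
Otherwise $v$ has exactly one neighbor in each of the $r$ current classes, and so has none in $K-y_0$. If $v$ came from $X$, let it displace its neighbor in $C$; if it came from $C$, let it displace its neighbor in $X$. No vertex is displaced twice, so the process stops.

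The vertices displaced from $X$ before $v$ are not movable in $f$, so they are not tree witnesses. Moreover, if $X\ne R$, then no vertex that has entered $X$ is adjacent to the tree witness of an arc into $X$. Indeed, that witness is not in $M$, so it would have a solo neighbor. Thus when $X\ne R$ we may still shift along any tree path that does not use $v$.

In case (a), move $v$ along its tree arc if it is a tree witness, and otherwise move it to an outer class to which it is movable. In case (b), add $v$ to $X$. In both cases, return $M$ to its classes, shift along the tree path from the class that received $v$, and add $Y-y_0$ in pairs to the inner classes that came from $B$. The resulting coloring is equitable.

So suppose (c) holds and (a) fails. Add $v$ to an inner class $C'$ in which it has no neighbor.

\smallskip\noindent\emph{Case 1: $X\ne R$, and some $z\in M$ is not adjacent to $v$.}
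Add $z$ to $C'$, add another vertex of $M$ to $R$, and shift along $P$. This does not use $v$, since (a) fails. The remaining $2b-2$ vertices of $M$ and $2b$ vertices of $Y$ complete the other $2b-1$ inner classes in pairs.

\smallskip\noindent\emph{Case 2: $X\ne R$, and $v$ is adjacent to all of $M$.}
Then $v$ came from $X$. Since (a) fails, $v$ has exactly one neighbor in $B$, and no neighbor in $\bigcup\SS$ outside $M$. Undo the process. Replace $v$ in $X$ by a vertex of $M$, add another vertex of $M$ to $R$, and shift along $P$. This is proper: $v$ is not a witness on $P$, and a witness entering $X$ comes from $R$, where $M$ has no neighbors. Add $v$ and a non-neighbor of $v$ from $Y$ to an inner class that came from $\SS$. Complete the other inner classes by pairs.

\smallskip\noindent\emph{Case 3: $X=R$.}
Now $R=V^-$ and $r=2b+1$. Replace $y_0$ in $X$ by two vertices of $M$. If $x_0\notin C'$, add $y_0$ to $C'$. If $x_0\in C'$, add to $C'$ a non-neighbor of $v$ from $Y-y_0$. One exists when $v=x_0$, because $K_{r,r}\not\subseteq G$. When $v\ne x_0$, the vertex $x_0$ has only one neighbor in $Y$, so $v$ has at most one by the choice of $y_0$. Again, complete the other inner classes by pairs.
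\end{proof}

\section{Proof of Theorem~\ref{thm:CLW}}

A \emph{base} consists of a nearly equitable coloring, a set $\AA_0$ of its classes with union $A_0$, a class $R_0\in\AA_0$ and a vertex $z_0\in V^+$, such that:
\begin{enumerate}[label=(B\arabic*)]
\item $V^-\in\AA_0$, and every class of $\AA_0$ reaches $V^-$ within $\AA_0$;
\item every vertex outside $A_0$ has a neighbor in every class of $\AA_0-R_0$;
\item the set $U$ of vertices outside $A_0$ with no neighbor in $R_0$ is nonempty, and $U\subseteq N(z_0)$;
\item if $|\AA_0|=r-2$, then no two vertices of $U$ lie at even distance along a cycle of $G-A_0-z_0$.
\end{enumerate}
Fix a base with $|\AA_0|$ \emph{maximum}. If there is no base, put $\AA_0=\emptyset$. A nearly equitable coloring is \emph{admissible} if its classes include those of $\AA_0$. Its accessible classes outside $\AA_0$ are \emph{new}. There is always a new class, by (B3) or because $V^-$ is new. An admissible coloring is \emph{optimal} if its number of accessible classes is \emph{minimum}. From now on, $a$ denotes this minimum and $b=r-a$.

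\subsection*{The case $b=1$}

Suppose $b=1$. Then every admissible coloring has $B=V^+$. Each $y\in B$ has exactly one neighbor in each accessible class, except that it may have two in one of them. By \eqref{eq:mob}, a vertex with at least three neighbors in $B$ is movable. By Lemma~\ref{lem:finish}, removable vertices have no solo neighbors. If there is a base, then in its own coloring the vertices of $U$ are removable neighbors of $z_0\in B$. Hence $|U|\le2$.

\begin{lem}\label{lem:thread}
In an admissible coloring, let $W\in\AA$ be a class whose movable vertices are all removable, and let $J$ be a component of $G[W\cup B]$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $J$ has a leaf in $B$, then $J$ is a path whose other end is in $W$.
\item No cycle of $J$ contains exactly one vertex of degree at least $3$ in $J$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), follow the path from the leaf until it meets a movable vertex or another leaf. If it meets a movable vertex, delete that vertex and interchange the two colors on the preceding part of the path. This contradicts Lemma~\ref{lem:finish}. So $J$ is a path without movable vertices. If both ends are in $B$, interchange the colors on $J$ and, unless $W=V^-$, delete a removable vertex of $W$. This gives the same contradiction. For (b), delete the vertex of degree at least $3$ and interchange the colors on the rest of the cycle.
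\end{proof}

For such a class $W$, choose a component $J$ with more vertices in $B$ than in $W$. By (a), its vertices in $B$ have degree $2$, so $\|J\|>|J|$. Delete leaves repeatedly to obtain the \emph{core} of $J$. A \emph{thread} is a path in the core whose ends have degree at least $3$ in $J$ and whose interior vertices have degree $2$ in $J$. By (b), the core is a connected union of internally disjoint threads. Each end lies on at least two threads, and some end lies on at least three.

An \emph{exit} of a set $\Theta\subseteq\AA$ is a vertex of $\bigcup\Theta$ that is movable to a class of $\AA\setminus\Theta$. A nonempty set $\Theta$ of new classes is a \emph{closed cell} if it has no arc to another new class. It is a \emph{narrow cell} if $V^-\notin\Theta$ and it has exactly one exit. For both kinds of cell,
\begin{equation}\label{eq:exit}
\text{every exit is movable to a class that reaches $V^-$ outside $\Theta$.}
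\end{equation}
For a closed cell that class is $R_0$. For a narrow cell, use the last arc leaving $\Theta$ on a path to $V^-$. Call a cell \emph{small} if no admissible coloring has a narrow cell with fewer classes. Rotating a cycle inside a small cell gives an admissible coloring in which it is still a small cell.

\begin{lem}\label{lem:key}
Let $\Theta$ be a small cell and $X\in\Theta$. Let $y_1x_1\dots y_mx_m$ be a path in $G[X\cup B]$ such that $y_1\in B$ has only one neighbor in $X$, and $x_m$ is the only movable vertex on the path. Then some set $\Omega\subseteq\Theta-X$ with $V^-\notin\Omega$ has exactly two exits. They lie in one class and are adjacent to $y_1$, and $X$ is the only class of $\AA\setminus\Omega$ to which they are movable.
\end{lem}

\begin{proof}
Interchanging the colors on $y_1x_1\dots y_m$ shows that $x_m$ is not removable. Let $\Omega$ consist of the classes reached within $\AA-X$ from the accessible classes to which $x_m$ is movable. Then $V^-\notin\Omega$, and $\Omega\subseteq\Theta-X$ by \eqref{eq:exit}. Since $\Theta$ is small, $\Omega$ has at least two exits. Outside $\Omega$, the only accessible class to which they are movable is $X$. Every path from $X$ to $V^-$ avoids $\Omega$, so the exits are removable.

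Suppose an exit $w$ has no neighbor among the $y_i$. Rotate a cycle through $\Omega$ that leaves $X$ with witness $x_m$ and returns with witness $w$, and then interchange the colors on $y_1x_1\dots y_m$. Now $B$ has lost a vertex and $X$ has gained one. If $X\ne V^-$, shift along one of the original paths from $X$ to $V^-$; its first witness is removable, so it is none of the $x_i$. This yields an equitable coloring.

Thus each exit has a neighbor $y_i$, which is not a solo neighbor. For $i>1$ the vertex $y_i$ has two neighbors in $X$, and so only one in each other class. Hence $i=1$, and the exits are the two neighbors of $y_1$ that share a class.
\end{proof}

\begin{lem}\label{lem:cell}
Let $\Theta$ be a strongly connected small cell. Then there is a base, and $U$ consists of two vertices of one class $W\in\Theta$. They are movable to no accessible class other than $R_0$, and they are the ends of three threads in $G[W\cup B]$.
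\end{lem}

\begin{proof}
Choose $W\in\Theta$ at maximum distance from $V^-$. By this choice and \eqref{eq:exit}, its movable vertices are removable. Consider the threads defined above.

Suppose an end $z$ of a thread is movable to a class $X\in\Theta$. Take any cycle in $\Theta$ that starts with the arc $WX$, witnessed by $z$. We claim that
\begin{equation}\label{eq:dagger}
\begin{gathered}
\text{some vertex of $B$ on the thread is a solo neighbor}\\
\text{of a movable vertex in a class of this cycle.}
\end{gathered}
\end{equation}
If not, then no witness on the cycle other than $z$ is adjacent to a vertex of $B$ on the thread. Rotate the cycle. The neighbor $y_1$ of $z$ on the thread now has only one neighbor in the new class $W$. Follow the thread from $y_1$ to its first movable vertex, and apply Lemma~\ref{lem:key}. The two exits must be $z$ and the original neighbor $u$ of $y_1$ in $X$. So $u$ has no neighbor in $W-z$, and $uz\notin E(G)$. Thus $u$ was movable before the rotation, a contradiction. This proves \eqref{eq:dagger}.

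Let $y$ be given by \eqref{eq:dagger}, and let $R$ be the class of its movable neighbor. Apply Lemma~\ref{lem:key} to this edge, obtaining $\Omega$. The exits of $\Omega$ are the two neighbors $z_1,z_2$ of $y$ in $W$. Hence every path from $W$ to $V^-$ starts with the arc $WR$, and $z_1,z_2$ are the only witnesses for this arc. In particular, $R$ and $\{z_1,z_2\}$ do not depend on the thread or the cycle.

Applying this to two threads at $z$ shows that $z_1$ and $z_2$ are their ends. Both are movable to $R\in\Theta$, so every thread at $z_1$ or $z_2$ is a path $z_1yz_2$. Thus the core is $K_{2,q}$ for some $q\ge3$. If some $z_i$ were movable to an accessible class other than $R$, that class would lie in $\Omega$. We could then choose the cycle in \eqref{eq:dagger} inside $\Omega$, which is impossible since $R\notin\Omega$. Now Lemma~\ref{lem:biclique}, with $\SS=\{W\}$ and $M=\{z_1,z_2\}$, gives a contradiction.

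So no end of a thread is movable to a class of $\Theta$, and all ends are exits. There are at least two, so $\Theta$ is closed, a base exists, and the ends lie in $U$. Since $|U|\le2$, the lemma follows.
\end{proof}

A narrow cell of minimum size over all admissible colorings would be small and strongly connected, contrary to Lemma~\ref{lem:cell}. So there are no narrow cells. Every admissible coloring has a strongly connected closed cell, and hence satisfies the conclusion of Lemma~\ref{lem:cell}. Consider the coloring of the base, with $U=\{z_1,z_2\}\subseteq W$.

If $W$ is the only new class, then $|\AA_0|=r-2$. Two of the three threads avoid $z_0$, and together they violate (B4).

Otherwise, let $X$ be a new class at maximum distance from $V^-$. Since $U\subseteq W$, we have $X\ne W$, and the movable vertices of $X$ are removable. The vertex $z_1$ has exactly three neighbors in $B$ and one in $X$. Each of the three is a leaf of $G[X\cup B]$, so by Lemma~\ref{lem:thread}(a) they lie in three distinct components, each a path of even order. Interchange the colors on one of these paths that avoids the neighbor of $z_1$ in $X$. In the resulting admissible coloring, $z_1$ has only two neighbors in $V^+$. This contradicts Lemma~\ref{lem:cell}, so $b\ne1$.

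\subsection*{The case $b\ge2$}

A \emph{layer} of an optimal coloring is a nonempty set $\SS$ of new classes with $V^-\notin\SS$, together with a \emph{root} $R\in\AA\setminus\SS$, such that every arc from $\SS$ to $\AA\setminus\SS$ ends at $R$. If $a\ge2$, then the new classes other than $V^-$ form a layer, with root $R_0$ or $V^-$. If $a=1$, we instead call $\SS=\{V^-\}$ a layer; it has no movable vertices and needs no root.

A \emph{state} is an optimal coloring with a layer whose size $\tau=|\SS|$ is minimum over all optimal colorings. A state is \emph{best} if $G[B]$ has as few obstructions as possible and, subject to this, as many edges as possible.

\begin{lem}\label{lem:layer}
In a state, $\SS$ is strongly connected and its movable vertices are removable. Each vertex of $\bigcup\SS$ has at most $b+1+\tau$ neighbors in $B$.
\end{lem}

\begin{proof}
We may assume $a\ge2$. Every path from $R$ to $V^-$ avoids $\SS$. A minimal nonempty sink of the digraph induced on $\SS$ is a layer, so it equals $\SS$. Let $W\in\SS$. If some classes of $\SS-W$ could not reach $R$ without passing through $W$, they would form a smaller layer with root $W$. So movable vertices of $W$ are removable. The last claim follows from \eqref{eq:mob}.
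\end{proof}

Fix a state and a class $W\in\SS$, and put $H=G[W\cup B]$. Every vertex of $H$, other than the movable vertices of $W$, has a neighbor in each class of $\AA-W$. So its degree $d_H$ in $H$ is at most $b+1$.

A \emph{position} is an independent dominating set $W'$ of $H$ with $|W'|=|W|$ that contains all movable vertices of $W$. Put $B'=V(H)\setminus W'$; then $\Delta(G[B'])\le b$. We have
\begin{equation}\label{eq:state}
\text{if $G[B']$ is equitably $b$-colorable, then replacing $W,B$ by $W',B'$ gives a state.}
\end{equation}
Indeed, the new coloring is admissible, and each vertex of $B'$ has a neighbor in each of the other $a$ classes. So only these classes can be accessible, and all of them are, by the minimality of $a$. The vertices of $W'\setminus W$ are not movable, so the layer persists.

\begin{lem}\label{lem:swap}
Let $W'$ be a position, let $y\in B'$ have exactly one neighbor $z$ in $W'$, and let $z\in W$. Suppose that $G[B'-y]$ is equitably $b$-colorable, and that each of its $b$-regular components is a component of $G[B]$. Then $z$ is not movable, and $W'':=W'-z+y$ is a position.
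\end{lem}

\begin{proof}
Color $G[B'-y]$ equitably. By Lemmas~\ref{lem:finish} and~\ref{lem:layer}, $z$ is not movable, so it has at most $b$ neighbors in $B'-y$. Let $U'$ be the set of vertices of $H$ not dominated by $W''$. Then $U'\subseteq N(z)$. Suppose $y'\in U'$.

If $z$ has a neighbor in all $b$ classes of $B'-y$, then it can replace $y'$, and $y'$ can join $W''$. Unless $W=V^-$, delete a removable vertex of $W$. This contradicts Lemma~\ref{lem:finish}. So we can add $z$ to a class of $B'-y$, obtaining a nearly equitable coloring with $z\in V^+$.

Let $\AA'$ consist of the classes that reach the small class within $\AA-W+W''$. It contains $\AA_0$. It also contains $W''$, which is either the small class or retains a removable vertex of $W$. So $|\AA'|>|\AA_0|$, and $\AA'$, $W''$, $z$ satisfy (B1)--(B3), with $U'$ as the set in (B3). Hence (B4) fails for them. Thus $b=2$, and two vertices $u,u'\in U'$ lie at even distance along a cycle of $G[B'-y]$. This is an even cycle of $G[B]$, so $u$ and $u'$ are nonadjacent solo neighbors of $z$ in the original state.

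The graph $F=G[B-u-u'+z]$ arises from a union of paths and even cycles by adding a vertex $z$ of degree at most $1$. At least two of these paths have odd order. So $F$ has a component of odd order, and since $|F|=2s$ it has at least two. The two sides of each component differ in size by at most $1$, or by at most $2$ for the component of $z$. Therefore $F$ is equitably $2$-colorable. Together with the class $W-z+u+u'$, less a removable vertex unless $W=V^-$, this contradicts Lemma~\ref{lem:finish}.
\end{proof}

Let $y_0\in B$ have exactly one neighbor in $W$. A \emph{walk} from $y_0$ is the following sequence of swaps. Put $W_{-1}=W$. Given $y_i$, let $x_i$ be its neighbor in $W_{i-1}$, and put $W_i=W_{i-1}-x_i+y_i$ and $B_i=V(H)\setminus W_i$. If $x_i$ lies in an obstruction $Q_i$ of $G[B_i]$, let $y_{i+1}$ be \emph{any} neighbor of $x_i$ in $Q_i$ that is not adjacent to $y_0$. Otherwise stop.

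\begin{lem}\label{lem:walk}
In a best state, $G[B]$ has no obstruction. If $y_0\in B$ has exactly one neighbor in $W$ and $d_H(y_0)\le b$, then every walk from $y_0$ is well defined and finite. Each $x_i$ is a vertex of $W$ that is not movable, and the last edge $y_mx_m$ satisfies $d_H(x_m)\le d_H(y_0)$. Walks from two distinct such vertices have distinct last edges.
\end{lem}

\begin{proof}
We treat two situations together:
\begin{enumerate}[label=(\roman*)]
\item $y_0$ lies in an obstruction $K$ of $G[B]$;
\item $G[B]$ has no obstruction, and $y_0$ is as in the statement.
\end{enumerate}
In (i), $K=K_{b,b}$ since $G[B]$ is $b$-colorable, and each vertex of $K$ has exactly one neighbor in $W$. In both situations Lemmas~\ref{lem:small} and~\ref{lem:swap} show that $W_0$ is a position. In (i) this applies to every vertex of $K$, so no vertex of $W$ has two nonadjacent neighbors in $K$.

Suppose that $W_0,\dots,W_i$ are positions, that $Q_0,\dots,Q_{i-1}$ are disjoint, and that each $Q_j$ meets $W$ only in $x_j$. For $j<i$, the vertex $x_j$ has at most $b-1$ neighbors in $B_i$, as $y_j$ and $y_{j+1}$ have left. So each $b$-regular component of $G[B_i]$ that avoids $x_i$ is a component of $G[B]$.

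Suppose $x_i$ lies in an obstruction $Q_i$. For $j<i$, the graph $Q_j-y_{j+1}$ is connected, lies in $B_i$ and contains $x_j$, so it is disjoint from $Q_i$. The neighbors of $y_{j+1}$ in $H$ lie in $Q_j+x_{j+1}$. Hence no vertex of $Q_i-x_i$ is adjacent to any of $y_1,\dots,y_i$.

In (ii), $y_0$ has fewer than $b$ neighbors in $B$, so $y_{i+1}$ exists. In (i), if $Q_i$ met $K$, then it would contain $K-y_0$, and regularity would force $x_i$ to be adjacent to all neighbors of $y_0$ in $K$. This was excluded above. So $Q_i$ avoids $K$, and again $y_{i+1}$ exists.

The vertex $y_{i+1}$ has $b$ neighbors in $Q_i$, so it has exactly one neighbor $x_{i+1}$ in $W_i$, and $x_{i+1}\in W$. The $b$-regular components of $G[B_i-y_{i+1}]$ are components of $G[B]$. In (i), $K-y_0$ is also a component of this graph, of order $2b-1$. So Brooks' Theorem and Lemmas~\ref{lem:small} and~\ref{lem:swap} show that $x_{i+1}$ is not movable and $W_{i+1}$ is a position.

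As the $Q_i$ are disjoint, the walk stops, say at step $m$. Every obstruction of $G[B_m]$ is one of $G[B]$, and $|B_m|=bs+1$. By Lemma~\ref{lem:small}(ii) and \eqref{eq:state}, we obtain a state. In (i) it has fewer obstructions than the best state, so (i) cannot occur. Every position $W'$ satisfies $\|G[B']\|=\|H\|-\sum_{w\in W'}d_H(w)$, and $d_H(x_i)=d_H(y_{i+1})=b+1$ for $i<m$. So in (ii),
\[
0\ge\|G[B_m]\|-\|G[B]\|=d_H(x_m)-d_H(y_0).
\]

Finally, a walk can be traced back from its last edge. The vertex $y_0$ has one neighbor in $W$, while for $i\ge1$ the vertex $y_i$ has exactly two, $x_{i-1}$ and $x_i$. Also, $Q_{i-1}-x_{i-1}$ is the component containing $y_i$ in the subgraph induced by $\{y\in B:d_H(y)=b+1\}$, and $y_{i-1}$ is the only neighbor of $x_{i-1}$ in $H$ outside $Q_{i-1}$.
\end{proof}

From now on the state is best. Lemma~\ref{lem:swap} with $W'=W$ gives
\begin{equation}\label{eq:nosolo}
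\text{no movable vertex in a class of $\SS$ has a solo neighbor.}
\end{equation}
Call $z\in W$ \emph{tight} if $d_H(z)=b+1$, \emph{heavy} if $d_H(z)\ge b+2$, and \emph{very heavy} if $d_H(z)>2b$. Heavy vertices are movable. Fix a proper $b$-coloring of $G[B]$, and let each tight vertex of $W$ \emph{select} two of its neighbors in $B$ with the same color. The selected pairs are the edges of a multigraph $T_W$ on $B$, whose components are independent sets of $G$. An edge $yz$ with $y\in B$ and $z\in W$ is \emph{spare} unless $z$ is tight and has selected $y$.

\begin{lem}\label{lem:tree}
Let $C$ be a component of $T_W$ that is a tree, possibly a single vertex. Then some spare edge meets $C$. If only one does, its end in $W$ is not movable.
\end{lem}

\begin{proof}
Suppose not. Root $C$ at the end of its spare edge if there is one. Otherwise $|C|\ge2$, and we root it at a leaf. List its vertices as $y_1,\dots,y_m$ in postorder, so that the proper descendants of each vertex immediately precede it. For $i<m$, let $x_i$ be the tight vertex that selected $y_i$ and its parent. If there is a spare edge, let $x_m$ be its movable end. Put $W_i=(W\setminus\{x_1,\dots,x_i\})\cup\{y_1,\dots,y_i\}$ and $B_i=V(H)\setminus W_i$.

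Suppose $W_{i-1}$ is a position and $x_i$ is defined. Then $x_i$ is the only neighbor of $y_i$ in $W_{i-1}$. Let $j<i$, and let $y_h$ be the parent of $y_j$. If $h\le i$, then $x_j$ has at most $b-1$ neighbors in $B_{i-1}-y_i$. If $h>i$, then $y_h$ is a proper ancestor of $y_i$ with at least two children. It has two neighbors in $W_{i-1}$, namely $x_h$ and the vertex that selected the edge of $C$ from $y_h$ toward $y_i$. So $y_h$ has at most $b-1$ neighbors in $B_{i-1}$. In either case, $x_j$ lies in no $b$-regular component of $G[B_{i-1}-y_i]$.

Hence Lemma~\ref{lem:swap} applies at every step. If there is a spare edge, step $m$ shows that $x_m$ is not movable. If there is none, step $m-1$ shows that $W_{m-1}$ dominates $y_m$. Both conclusions are false.
\end{proof}

Let each $z\in W$ distribute total weight at most $1$ as follows. A tight vertex gives $1/b$ to its selected pair and $1/b$ to each of its $b-1$ spare edges. Any other vertex gives $1/d_H(z)$ to each of its edges in $H$. A tree component $C$ of $T_W$ is \emph{poor} if the spare edges meeting it have total weight $1/b-\delta(C)$ with $\delta(C)>0$. All spare edges meeting a poor component end at heavy vertices. By Lemma~\ref{lem:tree} there are at least two, so one of them, say $yz$, ends at a very heavy vertex $z$. Fix such an edge, and say that $y$ is \emph{charged} in $W$. By Lemma~\ref{lem:layer},
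\begin{equation}\label{eq:delta}
\delta(C)\le\frac1b-\frac2{b+1+\tau}.
\end{equation}

\begin{lem}\label{lem:clear}
Let $y$ be charged in $W$ through the edge $yz$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\|y,W\|=2$, then on every cycle in $\SS$ that leaves $W$ with witness $z$, the witness entering $W$ is adjacent to $y$.
\item $\|y,W\|\ge2$ and $\omega(y)\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), suppose the entering witness $w$ is not adjacent to $y$, and rotate the cycle. By \eqref{eq:nosolo}, each vertex of $B$ still has a neighbor in each of the $a$ classes in $A$. So the new coloring is optimal and $\SS$ is still a layer. Since $B$ is unchanged, we have a best state.

In this state $y$ has exactly one neighbor in $W-z+w$, and at most $b-1$ in $B$. Start a walk at $y_0=y$. The vertex $w$ is movable back to its old class, so every $x_i$ belongs to $W$ and is not heavy. Let $C$ be the poor component of $T_W$ containing $y$, and suppose $y_i\in C$. Then $y_ix_i$ is not spare, so $x_i$ is tight and has selected $y_i$ and some $y'\in C$. By Lemma~\ref{lem:walk}, the walk cannot stop at $x_i$. So $y'\in Q_i$, and since $C$ is independent we may take $y_{i+1}=y'$. The walk never stops, a contradiction.

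For (b), \eqref{eq:nosolo} gives $\|y,W\|\ge2$. Suppose $\omega(y)=1$. By \eqref{eq:mob}, $z$ is movable to at least $b\ge2$ accessible classes, so to one in $\SS$. As $\SS$ is strongly connected, there is a cycle as in (a). Its last witness has $y$ as a solo neighbor, contrary to \eqref{eq:nosolo}.
\end{proof}

\subsection*{Finishing the proof of Theorem~\ref{thm:CLW}}

Fix $W\in\SS$. If we count at most $1/b$ on each spare edge, then each component $C$ of $T_W$ receives at least $|C|/b$ from its pairs and spare edges, or $|C|/b-\delta(C)$ if it is poor. Next, let $y\in B$ satisfy $\|y,W\|=1$ and $\omega(y)\ge2$. Then $d_H(y)\le b+1-\omega(y)$ by \eqref{eq:waste}. By Lemma~\ref{lem:walk}, the last edge of a walk from $y$ has weight at least $1/(b+1-\omega(y))$, and these edges are distinct for distinct $y$. Therefore
\begin{equation}\label{eq:count}
s\ge\frac{bs+1}{b}+\sum_{\substack{y\in B:\ \|y,W\|=1,\\ \omega(y)\ge2}}\Big(\frac1{b+1-\omega(y)}-\frac1b\Big)-\sum_{C\text{ poor}}\delta(C).
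\end{equation}
In particular, $T_W$ has a poor component. So every class of $\SS$ contains a very heavy vertex, and hence $a\ge2$ and $\tau\ge b$.

Add the inequalities \eqref{eq:count} over $W\in\SS$, and assign each term $-\delta(C)$ to the charged vertex of $C$. By Lemma~\ref{lem:clear}(b), all terms of the two sums now belong to vertices $y$ with $\omega(y)\ge2$. If $\varepsilon(y)$ is the total belonging to $y$, then
\begin{equation}\label{eq:eps}
\sum_y\varepsilon(y)\le-\tau/b.
\end{equation}
Fix $y$ with $2\le\omega:=\omega(y)\le b$. It has more than one neighbor in at most $\omega$ classes. So by \eqref{eq:delta},
\[
b\,\varepsilon(y)\ge\frac{(\tau-\omega)(\omega-1)}{b+1-\omega}-\frac{\omega(\tau+1-b)}{b+1+\tau}.
\]
Put $p=\tau+1-b\ge1$ and $q=b+1-\omega\ge1$. Since $\omega\le2(\omega-1)$, the right side is nonnegative if
\[
(p+q-2)(p+2b)\ge2pq.
\]
This holds for $q\ge2$, as $q\le b$. It holds for $q=1$ and $p\ge2$, as $(p-1)(p+4)\ge2p$. So $\varepsilon(y)<0$ forces $\tau=b=\omega$. In that case, if $y$ has only one neighbor in some class of $\SS$, then $\varepsilon(y)\ge1-\frac1b-\frac1{2b+1}>0$.

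Thus $\tau=b$, and every $y$ with $\varepsilon(y)<0$ is \emph{extreme}, meaning that it has exactly two neighbors in each class of $\SS$. By \eqref{eq:mob}, each very heavy vertex has exactly $2b+1$ neighbors in $B$, and is movable to $R$ and to every other class of $\SS$.

Let $Y_W$ be the set of extreme vertices charged in $W$. Apply Lemma~\ref{lem:clear}(a) to cycles of length two. It shows that each vertex of $Y_W$ is adjacent to every very heavy vertex in the other classes of $\SS$. Hence $|Y_W|\le2b+1$. By \eqref{eq:delta}, $\delta(C)\le\frac1{b(2b+1)}$ for each poor component, while the right side of \eqref{eq:eps} is $-1$. So equality holds throughout. That is, $|Y_W|=2b+1$ for every $W$, and the component of each $y\in Y_W$ meets exactly two spare edges, both ending at very heavy vertices.

For distinct $W,X\in\SS$, each very heavy vertex of $W$ has neighborhood $Y_X$ in $B$. Each vertex of $Y_W$ is adjacent to such a vertex, so $Y_W\subseteq Y_X$. Hence all the sets $Y_W$ equal one set $Y$, which is the neighborhood in $B$ of every very heavy vertex. Distinct vertices of $Y$ lie in distinct components of $T_W$, so both spare edges meeting the component of $y\in Y$ are incident with $y$. Thus each class of $\SS$ contains exactly two very heavy vertices. These vertices form a set $M$ that, with $Y$, $\SS$ and $R$, satisfies (K1)--(K3). This contradicts Lemma~\ref{lem:biclique} and proves Theorem~\ref{thm:CLW}. \qed

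\section{Proof of Theorem~\ref{thm:list}}

Put $t=\lfloor5k/4\rfloor$. From $r\ge8k-7$ we get
\begin{equation}\label{eq:num}
(t+1)(r-t-1)\ge kr,\qquad r\ge3t+k+1,\qquad r-(4k-2)>t.
\end{equation}
Indeed, with $j=t+1-k$, the first inequality says $r\ge k^2/j+2k+j$. All three can be checked directly for $k\le4$, and they follow from $k/4<j\le k/4+1$ for $k\ge5$.

We use induction on $n=|G|$. Fix an assignment $L$ of lists of size $r$, and put $s=\lceil n/r\rceil$. If $s=1$, use distinct colors; so let $s\ge2$. Some vertex $p$ meets at most $2k-1$ edges of a maximum cut, and hence has degree at most $4k-2$. Let $f$ be an SE $L$-coloring of $G-p$. A vertex $v$ is \emph{movable} to a color $\beta\in L(v)$ other than its own if it has no neighbor colored $\beta$. By \eqref{eq:num}, $p$ is movable to more than $t$ colors. If $n\mm r=1$, any of them completes an SE coloring. So assume $n\mm r\ge2$.

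Call a color \emph{full} if it is used $s$ times, and \emph{light} otherwise. Fewer than $n\mm r$ colors are full. It suffices to color $G$ so that one light class grows by one vertex and all other sizes are unchanged. Suppose this is impossible for every $f$.

Define the digraph on colors, witnesses and shifting as before, and call a color \emph{accessible} if it reaches a light color. Choose $f$ with as many accessible colors as possible. Let $\Phi$ be the set of inaccessible colors, and put $b=|\Phi|$ and $a=r-b\ge1$. Let $B$ and $A$ be the sets of vertices with inaccessible and accessible colors. Then $|B|=bs$ and $|A|\le as-1$, so at most $a-1$ accessible colors are full. Every list contains at least $a$ accessible colors, and no vertex of $B+p$ is movable to an accessible color.

If a sink contained in $\Phi$ has $h$ colors, then at least $h(r-h)s$ edges leave its classes. So $h(r-h)s<kn\le krs$. By \eqref{eq:num}, either $h\le t$ or $h\ge r-t$; call the sink \emph{small} or \emph{large} accordingly. Unions and intersections of sinks are sinks, and $r>3t$. Hence the union $\Theta$ of all small sinks is small. The vertex $p$ is movable to a color of $\Phi\setminus\Theta$, so large sinks exist, and their intersection $\Omega$ is large. Put $g=|\Omega|$. Then $g\ge r-t$ and $a\le t$, and
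\begin{equation}\label{eq:reach}
\text{every color of $\Phi\setminus\Theta$ reaches every color of $\Omega$.}
\end{equation}

For each full accessible color, fix an arc to a color that is closer to the light colors, and a \emph{chosen witness} for it. These arcs form a forest. For accessible $\alpha$, let $P_\alpha$ consist of the class of $\alpha$ and the chosen witnesses of arcs into $\alpha$. In this section, $y$ is a \emph{solo neighbor} of $z\in A$ if $f(y)\in\Omega$, $f(z)\in L(y)$, and $z$ is the only neighbor of $y$ in $P_{f(z)}$.

\begin{lem}\label{lem:listsolo}
Let $z\in A$. If $z$ is movable to an accessible color, then it has no solo neighbor. Otherwise it has at most $2t+k$.
\end{lem}

\begin{proof}
Put $\alpha=f(z)$. Suppose $z$ has a solo neighbor $y$ and is movable to an accessible color $\beta$. If $z$ is a chosen witness, take $\beta$ to be the head of its arc. Give $y$ the color $\alpha$ and $z$ the color $\beta$, and shift along the forest path from $\beta$. This is proper even if the path meets $\alpha$, by the definition of $P_\alpha$. By \eqref{eq:reach}, we can color $p$ and shift along a path in $\Phi$ to refill the class of $y$. This is a contradiction.

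Now suppose $z$ is not movable to an accessible color and has at least $2t+k+1$ solo neighbors. As in~\cite{KKX}, call one of them \emph{useful} if it is nonadjacent to another. Since $K_{k+1,k+1}\not\subseteq G$, at most $k-1$ are not useful. So at least $2t+2$ are useful. For a useful $y$,
\begin{equation}\label{eq:exch}
\text{$G[B-y+z]$ has no $L$-coloring that uses each color of $\Phi$ exactly $s$ times.}
\end{equation}
Otherwise, use such a coloring and give $y$ the color $\alpha$. All class sizes and the forest are preserved, and a solo non-neighbor of $y$ becomes movable to $\alpha$. This contradicts the choice of $f$.

By \eqref{eq:reach} and \eqref{eq:exch}, $z$ is movable to no color outside $\Theta$. So at least $r-1-t$ colors of $L(z)$ appear on its neighbors. Call a neighbor of $z$ in $G-p$ \emph{lonely} if its color is in $L(z)$ and appears on no other neighbor of $z$. Since $z$ has degree at most $r$, at most $2t+2$ of its neighbors in $G-p$ are not lonely. By \eqref{eq:exch}, no useful vertex is lonely, so equality holds. Thus $pz\notin E(G)$, and the neighbors that are not lonely form $t+1$ pairs of useful vertices, where each pair has its own color from $L(z)$.

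Take a shortest path from a color to which $p$ is movable to the color $\gamma$ of such a pair $\{y,y'\}$. Let $w$ be its last witness, or $w=p$ if the path is trivial. If $wz\in E(G)$, then $w$ is lonely. Giving $z$ the color of $w$, and $w$ the color $\gamma$, contradicts \eqref{eq:exch}. So $wz\notin E(G)$. Color $p$ and shift along the path, give $z$ the color $\gamma$, give $y$ and $y'$ the color $\alpha$, and shift along the forest path from $\alpha$. This is a coloring of the kind that we assumed impossible.
\end{proof}

For each $y\in B$ and each accessible $\alpha\in L(y)$, let $y$ divide a weight equally among its neighbors in $P_\alpha$. The weight is $1$ if $f(y)\in\Omega$, and $1/2$ otherwise. The total is at least $as(b+g)/2$. A single share exceeds $1/2$ only when it comes from a solo neighbor.

Put $m=2t+k$ and $\kappa=(b+1+m)/2$; then $r/2\le\kappa\le r$. By Lemma~\ref{lem:listsolo}, a vertex that is movable to an accessible color receives at most $r/2$, or at most $r$ if it is a chosen witness. Any other vertex of $A$ has at most $b+1$ neighbors in $B$, and receives at most $\kappa$. Hence
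\[
as(b+g)/2\le\kappa(as-1)+(a-1)(r-\kappa),
\]
that is,
\[
as(g-1-m)+(b+1+m)-(a-1)(r+a-1-m)\le0.
\]
Here $g-1-m\ge r-3t-k-1\ge0$, $as\ge2(a-1)$ and $a\le t$. So the left side is at least
\[
(a-1)(r-5t-k-2)+r+2t+k\ge-8(t-1)+9k-7+2t=9k-6t+1>0.
\]
This contradiction proves Theorem~\ref{thm:list}. \qed

\section{Concluding remarks}

1. Conjecture~\ref{conj:KKX} remains open, even for planar graphs with $3\le r\le8$. The proof of Theorem~\ref{thm:CLW} uses equal lists in two essential ways. It recolors $G[B]$ by induction on the number of colors. It also counts weights in a single layer, and with arbitrary lists the vertices of $B$ need not have the colors of that layer.

\medskip\noindent
2. Kierstead and Kostochka~\cite{KKnear} conjectured a description of all $r$-colorable graphs with maximum degree at most $r$ that have no equitable $r$-coloring. They proved that it is equivalent to Conjecture~\ref{conj:CLW}, so Theorem~\ref{thm:CLW} confirms it. For $r\ge6$, such a graph exists only when $r$ is odd, and its vertex set splits into one copy of $K_{r,r}$ and copies of $K_r$.

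\medskip\noindent
3. We chose the bound $8k-7$ in Theorem~\ref{thm:list} so that one formula covers every $k\ge2$, and we did not optimize it for large $k$.

\medskip\noindent
4. The proof of Theorem~\ref{thm:CLW} makes several nested extremal choices. It would be useful to know whether it can be turned into a polynomial-time algorithm, as the proofs of the Hajnal--Szemer\'edi Theorem in~\cite{KKshort,DeB} can.

\end{document}
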